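\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sd}{\mathsf d}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Mobile holes and the Gaussian power series]
{Lozenge tilings with mobile triangular holes\\ and the Gaussian power series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider random tilings by lozenges and triangular holes of side two, all pointing the same way, where the positions of the holes are summed over. For simply connected domains with free boundary, and for any positive weight on the holes, we determine the scaling limit and show that it is conformally invariant. The holes converge to the zeros of a power series with independent Gaussian coefficients, that is, to the Bergman determinantal process. Jointly, the multivalued height function converges to the argument of this series divided by $\pi$, plus an independent Gaussian free field. The result applies in particular to uniform tilings of a large triangle.
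\end{abstract}

\maketitle

\section{Introduction}

By a theorem of MacMahon \cite{mm}, the lozenge tilings of a hexagon are counted by a quotient of hyperfactorials $H(n)=0!\,1!\dotsm(n-1)!$. Ciucu, Eisenk\"olbl, Krattenthaler and Zare \cite{cekz} found such a formula when a triangle is removed from the center. Rosengren \cite{ro} allowed the triangle to be anywhere, at the price of a determinant that grows with its displacement.

A main reason for studying the dependence on the position is that holes behave like electric charges. Ciucu proved Coulomb's law for large classes of holes \cite{c1,c2} and identified the mean orientation of the lozenges with the electric field \cite{c3}. Dub\'edat \cite{du} obtained Coulomb's law for monomers. Ciucu and Krattenthaler \cite{ck} showed that a free boundary attracts a hole as a conductor would. For macroscopic holes, see \cite{bgg}. In these works finitely many holes are held in place, and it is natural to ask what happens when many holes are free to move. Mobile impurities in a related domino model were studied by Nakano and Sadahiro \cite{ns}, but we know of no scaling limit for such a gas.

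We answer this question for holes of side two. The simplest case is a triangle of side $2n$. This is the hexagon of \cite{ro} with its three short sides collapsed, and we break its hole of side $2n$ into $n$ holes of side two. Among all tilings by lozenges and $n$ such holes, pick one uniformly. Only a bounded number of holes, on average, stay at a macroscopic distance from the boundary. After a conformal map to the unit disc, they converge to the zeros of
$$\xi_0+\xi_1z+\xi_2z^2+\dotsb,$$
where the $\xi_k$ are independent standard complex Gaussians. Peres and Vir\'ag \cite{pv} proved that these zeros form the determinantal process with the Bergman kernel, which also describes outliers of Coulomb gases \cite{bgnw}. Our main result, Theorem~\ref{mt}, holds in general domains and identifies the series itself: the logarithm of its modulus is the electric potential of the tiling. Theorem~\ref{ft} gives the law that replaces Coulomb's when fixed holes are immersed in the gas.

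The proof is organized as follows.
$$\begin{CD}
\text{Tilings}@>\text{Kasteleyn}>\S\ref{ps}>\text{Pfaffian}\\
@. @V\S\S\ref{hs}\text{--}\ref{gs}V\text{maximum principle}V\\
\text{Gaussian power series}@<\text{random matrices}<\text{Appendix}<\text{Dirichlet Green function}
\end{CD}$$
The first step adapts the treatment of boundary monomers in \cite{gjl}. That construction was used in \cite{blq} to obtain the Neumann free field for dominoes in a half-plane, without holes. The passage from the inverse Kasteleyn matrix to the limit field follows Kenyon \cite{k2}. The new feature is that the holes couple the two discrete Cauchy--Riemann equations of the dimer model into $\bar\partial F=0$, $\partial G=tF$, which is Laplace's equation for $G$. We show that the free boundary forces $G=0$. The cumulants of the field are then cyclic integrals of the Green function, which we recognize by means of a Selberg-type integral over the disc.

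Two restrictions should be noted. The sides of our polygons must be long compared with the mesh, though they may be short compared with the domain. Moreover, the Pfaffian structure depends on the mobile holes having side two, so mobile holes of side one are not covered.

\section{Main result}

\subsection{Weighted enumeration of tilings}

We place the triangular lattice of unit side in $\mathbb C$, with one family of lines horizontal. Unit triangles are identified with their centers. They are \emph{black} if they point up and \emph{white} otherwise, and are denoted $b$ and $w$ accordingly. A \emph{lozenge} consists of two adjacent unit triangles. A \emph{hole} consists of a white triangle and its three neighbors.

A \emph{polygon} $D$ is the interior of a simple closed lattice path. A \emph{half-lozenge} is a unit triangle of $D$ together with a choice of one of its edges on $\partial D$; we think of it as a lozenge crossing that edge. A \emph{free tiling} is a dissection of $D$ into lozenges, holes and half-lozenges. We fix $t>0$ and put
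$$Z(D)=\sum_{\text{free tilings of }D}t^{\#\text{holes}}.$$
This is positive, since a lozenge tiling of the plane restricts to a free tiling. We choose a free tiling with probability proportional to its weight. If $T$ is a union of triangles inside $D$, then $Z(D\setminus T)$ is defined in the same way, with no tile allowed to enter $T$.

Let $\ell(D)$ be the least distance between two distinct corners or two disjoint sides of $D$. Let $\Omega\neq\mathbb C$ be a simply connected domain. We say that polygons $D=D_\delta$ \emph{approximate} $\Omega$ if, as $\delta\to0$,
$$\delta D\to\Omega\ \text{ in the sense of Carath\'eodory},\qquad \ell(D)\to\infty.$$
Dilations of a fixed hexagon are an example. Every $\Omega$ can be approximated, using polygons drawn on the lattice dilated by $k$, where $k\to\infty$ and $k\delta\to0$.

Writing $z\cdot z'=\Re(\bar zz')$, we encode a tiling by the distributions
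$$\langle\Pi_\delta,\chi\rangle=\sum_{\text{holes with center }w}\chi(\delta w),\qquad
\langle E_\delta,\psi\rangle=\sum_{\text{lozenges }bw}\delta(b-w)\cdot\psi(\delta w),$$
where $\chi,\psi\in C_c^\infty(\Omega)$ are real- and complex-valued, respectively. Up to a constant factor, $E_\delta$ is the field of \cite{c3} before averaging. Away from the holes it is the gradient of the height function, turned through a right angle.

\subsection{Notation}

Let $\Phi$ map $\Omega$ conformally onto the unit disc $\mathbb D$. We write
$$L(z,z')=\log\left|\frac{\Phi(z)-\Phi(z')}{1-\Phi(z)\overline{\Phi(z')}}\right|^2=\log|z-z'|^2+L_0(z,z').$$
This is a multiple of the Dirichlet Green function. The Bergman kernel and the conformal radius are
$$B(z,z')=\frac1\pi\,\partial_z\bar\partial_{z'}L_0(z,z'),\qquad \rho=\frac{1-|\Phi|^2}{|\Phi'|}.$$
We use the same notation for the domain $D$. The Gaussian power series on $\Omega$ is
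$$\cF=\sqrt{\Phi'}\,\sum_{k=0}^\infty\xi_k\Phi^k.$$
The Neumann free field $h$ is the centered Gaussian distribution, modulo constants, with covariance
$$-\frac1{2\pi^2}\Big(\log|\Phi(z)-\Phi(z')|+\log|1-\Phi(z)\overline{\Phi(z')}|\Big).$$
The whole-plane field $h_0$ has covariance $-(2\pi^2)^{-1}\log|z-z'|$. Gradients of real functions are viewed as complex numbers.

\subsection{Statement of main result}

\begin{theorem}\label{mt}
Let $D_\delta$ approximate $\Omega$, with the sets $\delta D_\delta$ uniformly bounded. Then, for every $t>0$, the pair $(\Pi_\delta,E_\delta)$ converges to $(\Pi,E)$, where $\Pi$ counts the zeros of $\cF$,
$$E=\frac1\pi\nabla\log|\cF|+i\nabla h,$$
and $\cF$ and $h$ are independent. The convergence is in law, jointly for any finite family of test functions.
\end{theorem}

Since $\nabla\log|\cF|=-i\nabla\arg\cF$, the limit corresponds to the multivalued height function $\pi^{-1}\arg\cF-h$. It does not depend on $t$.

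\begin{corollary}\label{tc}
Tile an upward triangle of side $2n$ uniformly at random by lozenges and $n$ holes, with no tile crossing the boundary. The conclusion of Theorem~\ref{mt} holds with $\delta=1/(2n)$ and $\Omega$ a triangle of side one.
\end{corollary}

Our second result concerns fixed holes in arbitrary positions.

\begin{theorem}\label{ft}
Let $D_\delta$ approximate $\Omega$. Let $T$ be a union of upward lattice triangles $T_1,\dots,T_k$ of fixed sides $2q_1,\dots,2q_k$, such that the $\delta T_j$ shrink to distinct points $z_j\in\Omega$. Then
$$\frac{Z(D\setminus T)}{Z(D)}\sim\prod_{j=1}^k\frac{3^{q_j^2/2}\,\delta^{q_j(q_j+1)}}{(2t)^{q_j}}\;
\det\Big(\partial_z^{a}\bar\partial_{z'}^{a'}B(z_j,z_{j'})\Big),$$
where rows and columns are indexed by pairs $(j,a)$ and $(j',a')$ with $0\le a<q_j$ and $0\le a'<q_{j'}$.
\end{theorem}

For instance, for two holes of side two the determinant is
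$$B(z_1,z_1)B(z_2,z_2)\Big(1-\big(1-e^{L(z_1,z_2)}\big)^2\Big).$$
At short distance the last factor is of order $|z_1-z_2|^2$, which is Coulomb's law. At large hyperbolic distance it tends to $1$, so the gas screens the interaction.

\begin{corollary}\label{oc}
Let $T$ be an upward triangle of side $2q$, and let $\rho$ be the conformal radius of $D$ at its center. As $\ell(D)\to\infty$ and $\rho\to\infty$, uniformly in the shape of $D$ and the position of $T$,
$$\frac{Z(D\setminus T)}{Z(D)}\sim\frac{3^{q^2/2}H(q)H(q+1)}{(2\pi t)^q\,\rho^{\,q(q+1)}}.$$
\end{corollary}

In particular, the number of holes per unit area at a large distance $d$ from a straight side is asymptotic to $1/(4\pi d^2)$. This inverse square profile is familiar from the Gouy--Chapman theory of ions at a charged wall.

\section{Proof of Theorems \ref{mt} and \ref{ft}}

We work in lattice units, with $d(z)$ the distance from $z$ to $\partial D$. Constants $C$ may depend on $t$, and $R_0$ is a large absolute constant. We always assume that $\ell(D)\ge R_0$.

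\subsection{The partition function as a Pfaffian}\label{ps}

Let $p_j$ be the lattice points of $\partial D$ in counterclockwise order, and let $s_j$ be the unit triangle of $D$ with edge $p_{j-1}p_j$. The $p_j$ and $s_j$ form the \emph{rim}. We define a planar graph $\Gamma$ whose vertices are the $p_j$ and the unit triangles of $D$. It has the following edges:
\begin{enumerate}
\item[(i)] an edge of weight $1$ between any two adjacent triangles;
\item[(ii)] for each white $w$ off the rim, three \emph{chords} of weight $t/3$ joining its neighbors in pairs, drawn close to the edges at $w$;
\item[(iii)] for each $j$, three edges of weight $1$ joining $p_{j-1}$, $p_j$ and $s_j$ in pairs.
\end{enumerate}
If $s_j=s_{j+1}$, this gives a double edge.

A perfect matching determines a free tiling. A chord around $w$ forces $w$ to be matched with its third neighbor, so each hole arises in three ways, of total weight $t$. An edge at $s_j$ from the $j$th triple in (iii) gives a half-lozenge crossing $p_{j-1}p_j$.

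Conversely, given a tiling, each $p_j$ must be assigned to one of its two boundary edges. A crossed edge must receive one point, and an uncrossed edge zero or two. The choice for one $p_j$ determines all the others, and is consistent when the number of uncrossed edges is even. This always holds, because the perimeter and the number of half-lozenges both have the parity of the number of unit triangles in $D$. Hence the matchings have total weight $2Z(D)$.

We now orient $\Gamma$ so that each bounded face has an odd number of clockwise edges. Orient the edges (i) from black to white, which takes care of the hexagons. Add the edges (iii) one by one, with the edges $p_{j-1}p_j$ last. Each closes at most one face and can be oriented to suit it. Finally, orient the chords counterclockwise around $w$. A chord cuts off a triangle with one clockwise edge and leaves the count in the remaining face unchanged.

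Let $K$ be the resulting skew-symmetric weighted adjacency matrix. By Kasteleyn's theorem \cite{ka}, all matchings appear in $\Pf K$ with the same sign. Consequently \cite{k1}, the probability that given disjoint edges occur is the product of their weights times the absolute value of the Pfaffian of $K^{-1}$ restricted to their endpoints.

\begin{lemma}\label{rl}
If $x$ and $y$ are on the rim, then $|K^{-1}(x,y)|\le1$.
\end{lemma}

\begin{proof}
By Cramer's rule, $2Z(D)|K^{-1}(x,y)|$ is at most the total weight of the matchings of $\Gamma\setminus\{x,y\}$. Such a matching gives a free tiling if a deleted triangle is declared a half-lozenge, with a fixed choice of edge. The tiling prescribes the parity of the number of points assigned to each boundary edge. As above, this leaves at most two assignments. The total weight is therefore at most $2Z(D)$.
\end{proof}

For a real function $\phi$ on $\Gamma$, we write $f$ and $g$ for its restrictions to black and white triangles. Let $S$ denote summation over the three adjacent triangles, and put
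$$Af(b)=\frac t3\sum_{w\sim b}\big(f(b_w^+)-f(b_w^-)\big),$$
where $b,b_w^+,b_w^-$ are the neighbors of $w$ in counterclockwise order. Where $d\ge1$, the equation $K\phi=0$ reads
\begin{equation}\label{eq}
-Sf=0,\qquad Sg+Af=0.
\end{equation}

Next, consider a straight part of $\partial D$. Before the chords are added, the face at $p_j$ is a quadrilateral, and exactly one of its two edges of type (i) is clockwise. After reversing all edges at $p_j$ if necessary, we thus have $s_j\to p_j\to s_{j+1}$. The triangular faces then force $p_j\to p_{j-1}$. Let $I_j=\sum_xK(s_j,x)\phi(x)$, summed over unit triangles only. The equations $K\phi=0$ at $s_j$ and $p_j$ are
$$I_j+\phi(p_j)-\phi(p_{j-1})=0,\qquad \phi(s_{j+1})-\phi(s_j)+\phi(p_{j-1})-\phi(p_{j+1})=0.$$
Eliminating the $\phi(p_j)$ gives the boundary condition
\begin{equation}\label{bc}
\phi(s_{j+1})-\phi(s_j)+I_j+I_{j+1}=0.
\end{equation}

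\subsection{A maximum principle}\label{hs}

Let $\omega=e^{2\pi i/3}$. The neighbors of $w$ are $w+v_k$, where $v_k=i\omega^k/\sqrt3$. There is a function $\eta$ from unit triangles to cube roots of unity such that $\eta(w+v_k)=\omega^k\eta(w)$. It satisfies $\eta(x+1)=\omega\eta(x)$. If $f=\Re(\eta F)$ and $g=\Re(\eta G)$ with $F$ and $G$ smooth, Taylor's formula gives
\begin{equation}\label{ta}
\begin{split}
Sg&=\Re(-i\sqrt3\,\eta\,\partial G)+O(|\nabla^2G|),\\
Af&=\Re(i\sqrt3\,t\,\eta F)+O(|\nabla F|).
\end{split}
\end{equation}
Accordingly, we put $\sd_x=t^{-1}\partial_x$ and $\nu(x)=1$ for black $x$, and $\sd_x=1$ and $\nu(x)=0$ for white $x$. With maxima taken over the unit triangles of $D$, let
$$\|\phi\|=\max\,d(x)^{\nu(x)}|\phi(x)|,\qquad [\phi]_R=\max_{d(x)\le R}|\phi(x)|.$$

We need the coupling function $Q(b,w)$ of the plane; see \cite{k1} and \cite[Thm.~4.3]{k3}. It is a fundamental solution of $S$ in each variable, equals $1/3$ on adjacent pairs, and satisfies
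\begin{equation}\label{qa}
Q(b,w)=-\frac1\pi\Im\frac{\eta(b)\bar\eta(w)}{b-w}+O(|b-w|^{-2}).
\end{equation}

\begin{lemma}\label{cl}
Let $u$ be a real function on the black triangles in a disc of radius $r\ge10$. Suppose that $|u|\le m$, and that $|Su|\le e$ wherever $Su$ is defined. On the concentric disc of radius $r/2$,
$$u=\Re(\eta F)+O(m/r+er),$$
where $F$ is holomorphic and $|F|\le Cm$. The same holds for white triangles, with $F$ antiholomorphic.
\end{lemma}

\begin{proof}
Extend $u$ by zero, so that $u(b)=\sum_wQ(b,w)Su(w)$. The interior terms contribute $O(er)$. There are $O(r)$ further terms along the circle, each with $|Su|\le3m$, and in these we insert \eqref{qa}. The white case is symmetric.
\end{proof}

\begin{lemma}\label{mp}
Let $\phi$ satisfy \eqref{eq} where $d\ge1$. Let $U$ be a bounded complex harmonic function on $D$, put $m=\|\phi\|+\sup|U|$, and let $R\ge R_0$. Suppose that $\sigma$ is superharmonic on $D$ and that
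$$|g(w)-\Re(\eta U)(w)|\le\sigma(z)\quad\text{whenever } d(z)=R,\ |w-z|\le2.$$
Then, for $d(x)\ge2R$,
$$d(x)^{\nu(x)}\big|\phi(x)-\Re\big(\eta(x)\sd_xU(x)\big)\big|\le C\Big(\frac mR+\sup_{|z-x|\le d(x)/2}\sigma(z)\Big).$$
\end{lemma}

\begin{proof}
Consider a disc with center $z$ and large radius $r=d(z)/2$. By Lemma~\ref{cl}, $f=\Re(\eta F)+O(m/r^2)$ on the disc of half the radius, with $|F|\le Cm/r$. Let $X$ be the primitive of $tF$ vanishing at $z$. By \eqref{eq} and \eqref{ta}, $S(g-\Re(\eta X))=O(m/r^2)$ on the disc of radius $r/4$. A second use of Lemma~\ref{cl} gives an antiholomorphic $Y$ such that the harmonic function $G_z=X+Y$ satisfies $|G_z|\le Cm$ and
\begin{equation}\label{la}
\phi(x)=\Re\big(\eta(x)\sd_xG_z(x)\big)+O\big(m\,d(x)^{-1-\nu(x)}\big)
\end{equation}
on the disc of radius $r/8$.

Nearest white triangles have different values of $\eta$. Thus two such functions differ by $O(m/d)$ well inside the overlap of their discs. By harmonicity, their $k$th derivatives differ by $O(m/d^{k+1})$. We glue them by a Whitney partition of unity subordinate to discs of radius $d(z)/100$. This gives a smooth function $G$ on $\{d\ge R_0/2\}$ that satisfies \eqref{la} and
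$$|\nabla G|\le Cm/d,\qquad|\Delta G|\le Cm/d^3.$$

The conformal radius of $D$ satisfies $d\le\rho\le4d$ and $\Delta\log\rho=-4/\rho^2$, so $\Delta(1/\rho)\ge4/\rho^3$. Hence $|G-U|+Cm/\rho$ is subharmonic on $\{d>R\}$ when $C$ is large. On $\{d=R\}$, the hypothesis at two triangles with different $\eta$ gives $|G-U|\le C(\sigma+m/R)$. By the maximum principle, a bound of this form holds throughout $\{d\ge R\}$. Together with \eqref{la}, this proves the claim for white $x$. For black $x$, we also use the interior gradient estimate for $G-U$ on the disc $|z-x|\le d(x)/2$.
\end{proof}

The choice $U=0$, $\sigma=[\phi]_{R+2}$ gives $\|\phi\|\le C\|\phi\|/R+CR[\phi]_{2R}$. Thus there is $R_1$, depending only on $t$, such that every $\phi$ as in Lemma~\ref{mp} satisfies
\begin{equation}\label{nb}
\|\phi\|\le C[\phi]_{R_1}.
\end{equation}
The next lemma passes from a layer of bounded width to the rim.

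\begin{lemma}\label{bl}
For all $\eps>0$ and $R$ there are $R'$ and $C'$ with the following property. Suppose that $|\phi|+|K\phi|\le\beta$ on the rim, and that $K\phi=0$ at all other triangles with $d\le R'$. Then $[\phi]_R\le\eps[\phi]_{R'}+C'\beta$.
\end{lemma}

\begin{proof}
Extend $f$ and $g$ by zero outside $D$. Within distance $R'$ of $\partial D$, on either side, we have
$$|Sf|\le C\beta,\qquad |Sg(b)|\le C\beta+C\max_{|b'-b|\le1}|f(b')|.$$
Let $u$ be $f$ or $g$, and apply Lemma~\ref{cl} to a disc of radius $r$ centered at $z\in\partial D$. Within distance $10$ of $z$, the function $u$ vanishes at two exterior triangles with different $\eta$. For $10\le R\le r/4$, it follows that
$$\max_{|x-z|\le R}|u|\le\frac{CR}r\max_{|x-z|\le r}|u|+Cr\max_{|x-z|\le r}|Su|.$$
Use this for $g$, and then for $f$ with $(R,r)$ replaced by $(r+1,R')$. We get
$$[\phi]_R\le C\big(R/r+r^2/R'\big)[\phi]_{R'}+CrR'\beta.$$
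It remains to choose first $r$ and then $R'$ large.
\end{proof}

\subsection{The half-plane}

The following Liouville theorem is the source of the Dirichlet condition. Its proof depends on $t$ being positive.

\begin{lemma}\label{hp}
In a half-plane bounded by a lattice line, let $\phi$ satisfy $K\phi=0$ off the rim, together with \eqref{bc}. If $\|\phi\|<\infty$, then $f=g=0$.
\end{lemma}

\begin{proof}
Rotate so that the half-plane lies above a horizontal line, and number its rows $0,1,\dots$. Let $f_n$ and $g_n$ be the Fourier transforms of $f$ and $g$ along row $n$. They form a bounded family of distributions in $\theta\in\mathbb R/4\pi\mathbb Z$. The sum and the difference (right minus left) over two horizontal neighbors become multiplication by
$$\lambda=2\cos(\theta/2),\qquad\mu=2i\sin(\theta/2).$$
A bounded sequence of distributions multiplied by $\lambda^n$ tends to zero on $\{|\lambda|<1\}$, and likewise for $\lambda^{-n}$ on $\{|\lambda|>1\}$.

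Suppose first that the $s_j$ are black. With $\tilde g_n=g_n-t\mu f_n/3$ for $n\ge0$, the equations are
$$f_{n+1}=-\lambda f_n,\qquad \tilde g_{n-1}+\lambda\tilde g_n+t\lambda\mu f_n=0,\qquad \mu f_0=\lambda\tilde g_{-1}.$$
Here the case $n=0$ of the second equation defines $\tilde g_{-1}$, which is the transform of $-I_j$. Where $|\lambda|>1$, boundedness gives $f_0=0$. Where $|\lambda|<1$, iteration gives $\tilde g_{-1}=-t\lambda\mu f_0/(1-\lambda^2)$, so that
$$\mu\Big(1+\frac{t\lambda^2}{1-\lambda^2}\Big)f_0=0.$$
Again $f_0=0$.

Suppose next that the $s_j$ are white. With $\tilde g_n=g_n+t\mu f_n/3$, the equations are, for $n\ge1$,
$$f_{n-1}=-\lambda f_n,\quad \tilde g_{n+1}+\lambda\tilde g_n=t\lambda\mu f_n,\quad \tilde g_1=-\lambda g_0,\quad \mu g_0=\lambda^2f_0.$$
Where $|\lambda|<1$, boundedness gives $f_n=0$ for all $n$. Where $|\lambda|>1$, iteration gives $g_0=t\mu f_0/(\lambda^2-1)$, so that
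$$\Big(\lambda^2+\frac{t|\mu|^2}{\lambda^2-1}\Big)f_0=0.$$

In both cases, all $f_n$ are supported on the finite set $\{|\lambda|=1\}$. Being transforms of bounded sequences, they are sums of point masses, and the recursion changes these masses only by signs. Since $|f|\le C/d$, we conclude that $f=0$.

In the first case we are left with $\lambda^2g_0=0$ and $g_{n-1}=-\lambda g_n$. Thus all $g_n$ vanish where $\lambda\ne0$, and by boundedness also where $|\lambda|<1$. In the second case $\mu g_0=0$ and $g_{n+1}=-\lambda g_n$. Thus all $g_n$ vanish where $\mu\neq0$, and by boundedness also where $|\lambda|>1$. Hence $g=0$.
\end{proof}

\subsection{The inverse Kasteleyn matrix}\label{gs}

We first treat a source on the rim, and then use skew-symmetry to reach sources in the interior.

\begin{lemma}\label{rs}
Uniformly for $y$ on the rim, $d(x)^{\nu(x)}K^{-1}(x,y)\to0$ as $\ell(D)\to\infty$ and $d(x)\to\infty$.
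\end{lemma}

\begin{proof}
Let $\phi=K^{-1}(\cdot,y)$. Lemma~\ref{rl}, Lemma~\ref{bl} and \eqref{nb} give $\|\phi\|\le C$.

Fix $R\ge R_0$. We claim that there is $r$ such that, if $\ell(D)\ge r$, then $|g(w)|\le1/R$ for all $w$ with $d(w)\le R+2$ at distance at least $r-2$ from $y$ and from the corners. Otherwise, center a sequence of counterexamples at $w$. Along a subsequence, $D$ converges to a half-plane and $\phi$ converges to a non-zero function as in Lemma~\ref{hp}. This is impossible.

We may therefore apply Lemma~\ref{mp} with $U=0$ and $\sigma=1/R+C\sigma_0$. Here $\sigma_0(z)$ is the probability that Brownian motion from $z$ comes within distance $r$ of $y$ or of a corner before leaving $D$.

To bound $\sigma_0$, let $\ell(D)\ge4\Lambda$ and $d(z)\ge2\Lambda$, with $\Lambda>2r$. The discs of radius $2\Lambda$ around the corners are disjoint. Starting at distance $\Lambda$ from a corner, the motion reaches distance $r$ before distance $2\Lambda$ with probability $\log2/\log(2\Lambda/r)$. With probability bounded below, it surrounds the corner before reaching distance $2\Lambda$, and hence meets $\partial D$. The expected number of such attempts is therefore bounded. The same argument applies to $y$. It follows that $\sigma_0(z)\le C/\log(2\Lambda/r)$. Now let $\Lambda\to\infty$ and then $R\to\infty$.
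\end{proof}

We need a fundamental solution $P$ of \eqref{eq} in the whole plane. Put
$$P(b,b')=0,\qquad P(w,b)=-P(b,w)=Q(b,w).$$
To define $P(\cdot,w')$ on white triangles, start from
$$g_*(w)=\frac t\pi\Im\big(\eta(w)\bar\eta(w')\big)\log|w-w'|^2,\qquad g_*(w')=0.$$
By \eqref{ta} and \eqref{qa}, the error $e=Sg_*-AQ(\cdot,w')$ is $O(|b-w'|^{-2})$. Set $P(w,w')=g_*(w)-\sum_bQ(b,w)e(b)$. The sum converges absolutely, is bounded, and tends to zero as $|w-w'|\to\infty$. In all cases, as $|x-y|\to\infty$,
\begin{equation}\label{pa}
P(x,y)=\frac t\pi\Im\big(\eta(x)\bar\eta(y)\,\sd_x\bar\sd_y\log|x-y|^2\big)+o\big(|x-y|^{-\nu(x)-\nu(y)}\big).
\end{equation}

\begin{proposition}\label{kp}
Let $\ell(D)$, $d(x)$ and $d(y)$ tend to infinity. If $y$ is white, assume that $D$ has diameter $O(d(y))$. Then, with $L_0$ referring to $D$,
\begin{align*}
K^{-1}(x,y)&=P(x,y)+\frac t\pi\Im\big(\eta(x)\bar\eta(y)\,\sd_x\bar\sd_yL_0(x,y)\big)\\
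&\quad+o\big(d(x)^{-\nu(x)}d(y)^{-\nu(y)}\big).
\end{align*}
\end{proposition}

\begin{proof}
Let $N=d(y)$ and $\phi=N^{\nu(y)}K^{-1}(\cdot,y)$. By Lemma~\ref{rs} and skew-symmetry, $\phi\to0$ uniformly on the rim.

If $y$ is black, let $\phi^0=NP(\cdot,y)$. If $y$ is white, let $\phi^0$ be $P(\cdot,y)$ minus the solution $f=0$, $g=(t/\pi)\Im(\eta\,\bar\eta(y))\log N^2$ of \eqref{eq}. By \eqref{pa}, $\phi^0$ is bounded on $\{d\le N/2\}$. The difference $\phi^1=\phi-\phi^0$ satisfies \eqref{eq} wherever $d\ge1$. Applying \eqref{nb} to $\phi^1$ and Lemma~\ref{bl} to $\phi$, we obtain
$$\|\phi^1\|\le C+C\eps(\|\phi^1\|+1)+o(1).$$
Thus $\|\phi^1\|$ is bounded. Lemma~\ref{bl} now shows that $[\phi]_R\to0$ for each fixed $R$.

Consider the harmonic function
$$U(z)=-\frac{it}\pi\,\bar\eta(y)N^{\nu(y)}\,\bar\sd_y\big(L_0(z,y)+\log N^2\big),$$
where $N$ is held fixed in the differentiation. Since $L$ vanishes on $\partial D$, the boundary values of $U$, and hence $U$ itself, are bounded. Beurling's estimate gives $|L(z,y')|\le C(d(z)/N)^{1/2}$ when $d(z)\le N/4$ and $|y'-y|\le N/4$. By harmonicity in $y'$, the same bound holds for $N\bar\partial_yL(z,y)$. Together with \eqref{pa}, this shows that $g^0+\Re(\eta U)\to0$ on each layer of fixed width. Hence $g^1-\Re(\eta U)\to0$ there. Apply Lemma~\ref{mp} to $\phi^1$ with a constant $\sigma=o(1)$, and let $R\to\infty$.
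\end{proof}

\subsection{Fixed holes}

We now prove Theorem~\ref{ft}. By Proposition~\ref{kp},
\begin{equation}\label{bb}
t\delta^{-2}K^{-1}(b,b')=\Im\big(\eta(b)\bar\eta(b')B(\delta b,\delta b')\big)+o(1),
\end{equation}
uniformly for $\delta b$ and $\delta b'$ in compact subsets of $\Omega$. There, the left side is annihilated by $S$ in each variable.

Such asymptotics can be differentiated. Put $\Sigma f(b)=f(b)+f(b+1)+f(b+2)$. If $Sf=0$ and $f(b)=\Re(\eta(b)F(\delta b))+o(1)$ locally uniformly, with $F$ holomorphic, then
\begin{equation}\label{df}
\delta^{-1}\Sigma f(b)=\Re\big(\eta(b)(\bar\omega-1)F'(\delta b)\big)+o(1).
\end{equation}
Indeed, Lemma~\ref{cl} shows that the left side is locally bounded. It is also annihilated by $S$. By the same lemma, it equals $\Re(\eta(b)\tilde F(\delta b))+o(1)$ along subsequences, with $\tilde F$ holomorphic. Summation by parts against $\bar\eta(b)\chi(\delta b)$, for test functions $\chi$, identifies $\tilde F$ as $(\omega+2\omega^2)F'=(\bar\omega-1)F'$.

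A row of $q_j$ holes along the base of $T_j$ forces lozenges in the rest of $T_j$, as in \cite{c3}. Each of these holes is represented by its horizontal chord with probability $1/3$. It follows that $Z(D\setminus T)/Z(D)$ is the absolute value of the Pfaffian of $K^{-1}$ restricted to the black triangles $b_j,b_j+1,\dots,b_j+2q_j-1$ along the bases.

By unitriangular row and column operations, we replace evaluation at these triangles by evaluation of $\Sigma^a$ at $b_j$ and $b_j+1$, for $0\le a<q_j$. We then use \eqref{bb} and \eqref{df}. For a Hermitian matrix $\mathsf B$, the real skew form $\Im\sum\zeta_j\mathsf B_{jk}\bar\zeta'_k$ has Pfaffian $\pm\det\mathsf B$, as one sees by diagonalizing $\mathsf B$. Here each coordinate is written in the real basis $\eta(b_j)$, $\omega\eta(b_j)$, which contributes a factor $\sqrt3/2$. Since $|\bar\omega-1|^2=3$, we obtain the stated determinant, which is a positive Gram determinant, multiplied by
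$$\prod_j\prod_{a=0}^{q_j-1}\frac{\sqrt3\,\delta^2}{2t}\,(3\delta^2)^a=\prod_j\frac{3^{q_j^2/2}\delta^{q_j(q_j+1)}}{(2t)^{q_j}}.$$
This proves Theorem~\ref{ft}.

For Corollary~\ref{oc}, move $T$ to the origin and take $\delta=1/\rho$. By compactness of normalized univalent functions, every sequence of polygons has a subsequence approximating a domain of conformal radius $1$ at the origin. By conformal covariance of $B$, the determinant has the same value as at the center of $\mathbb D$. There $B=\pi^{-1}\sum_a(a+1)(z\bar z')^a$, which gives $\pi^{-q}H(q)H(q+1)$.

\subsection{Cumulants}

Fix $\psi\in C_c^\infty(\Omega)$ and write $\psi^+=\psi$, $\psi^-=\bar\psi$. For $z\neq z'$, let
$$M^{++}=\partial_zL,\qquad M^{+-}=\partial_z\bar\partial_{z'}L,\qquad M^{-+}=L,\qquad M^{--}=\bar\partial_{z'}L.$$
With indices modulo $k$, define
\begin{equation}\label{ck}
c_k=(-1)^{k-1}(k-1)!\int_{\Omega^k}\sum_{\tau\in\{\pm\}^k}\prod_{j=1}^k\psi^{\tau_j}(z_j)M^{\tau_j\tau_{j+1}}(z_j,z_{j+1}).
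\end{equation}
For $k=1$ we replace $L$ by $L_0$. For $k=2$ we add $2\Re\big(\psi(z_1)\psi(z_2)/(z_1-z_2)^2\big)$ to the integrand. All these integrals then converge absolutely. They are real, since conjugation reverses the cycle and the signs. Let $V(\psi)$ be the variance of $2\pi\langle i\nabla h_0,\psi\rangle$.

For an edge $e=bw$ of type (i), put $a(e)=2\pi\delta(b-w)\cdot\psi(\delta w)$, and let $X_\delta$ be the sum of $a(e)$ over the matched edges of this type. By \eqref{bb}, the expected number of holes in a compact subset of $\Omega$ is bounded. Hence $X_\delta-2\pi\langle E_\delta,\psi\rangle\to0$ in probability.

\begin{proposition}\label{cp}
Under the assumptions of Theorem~\ref{mt}, the $k$th cumulant of $X_\delta$ tends to $c_k$ for $k\ne2$, and to $c_2+V(\psi)$ for $k=2$.
\end{proposition}

\begin{proof}
Let $K_\alpha$ be obtained from $K$ by multiplying the weight of each edge $e$ of type (i) by $e^{\alpha a(e)}$, and let $K'$ be its derivative at $\alpha=0$. For small $\alpha$,
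\begin{equation}\label{te}
\log\mathbb E\,e^{\alpha X_\delta}=\log\frac{\Pf K_\alpha}{\Pf K}=\sum_{m\ge1}\frac{(-1)^{m-1}}{2m}\Tr\big(K^{-1}(K_\alpha-K)\big)^m.
\end{equation}
Each of these edges has one endpoint of each color. The traces are therefore unchanged if $K^{-1}(x,y)$ is multiplied by $\delta^{1-\nu(x)-\nu(y)}$. By Proposition~\ref{kp}, the relevant entries then become $O(1/(1+|x-y|))$. The contribution of the $m$th trace to the $k$th cumulant is thus $O(\delta^{k-m})$ for $3\le m\le k$, and $O(\delta^{k-2}|\log\delta|)$ for $m\le2$.

Let $k\ge3$. Only $m=k$ survives, giving
$$\frac{(-1)^{k-1}(k-1)!}2\sum\prod_{j=1}^kK'(y_j,x_j)K^{-1}(x_j,y_{j+1}),$$
summed over oriented edges $y_jx_j$. Our bound on the entries is integrable after rescaling. By dominated convergence, we may replace $K^{-1}(x,y)$ by
$$\frac t{2\pi i}\,\eta(x)\bar\eta(y)\,\sd_x\bar\sd_y\big(L(\delta x,\delta y)\big)+\text{complex conjugate}.$$
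Expand the product. If the two factors next to some edge make different choices, we get a phase $\eta(w)^{\pm2}$ at its white endpoint, and the sum tends to zero. Two conjugate terms remain, which cancels the factor $1/2$. In the first of them, summing over the three edges at $w$ gives
\begin{align*}
\sum_{b\sim w}K'(w,b)\bar\eta(w)\eta(b)&=i\sqrt3\,\pi\delta\,\psi(\delta w),\\
\sum_{b\sim w}K'(b,w)\bar\eta(b)\eta(w)&=i\sqrt3\,\pi\delta\,\bar\psi(\delta w).
\end{align*}
These two orientations correspond to $\tau_j=+$ and $\tau_j=-$. Each edge also carries a factor $t/(2\pi i)$, and a factor $\delta/t$ from the derivative at its black endpoint. The constants multiply to $\sqrt3\,\delta^2/2$, the area per white triangle. We thus have a Riemann sum for $c_k$.

For $k\le2$, let $P_0$ be the part of $P$ that joins opposite colors, and write $K^{-1}=P_0+(K^{-1}-P_0)$. After the rescaling above, the entries of $K^{-1}-P_0$ are $O\big(\delta+\delta|\log(\delta+\delta|x-y|)|\big)$. The terms containing this difference therefore converge to $c_k$ by the same argument.

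The remaining terms are the mean and the variance of $X_\delta$ for the random lozenge tiling of the plane with coupling function $Q$ \cite{k1}. The mean vanishes since $\sum_{b\sim w}a(bw)=0$. In that tiling, $\pm(\mathbf 1_e-1/3)$ is the increment of the height function $\mathsf h$ across $e$. Summation by parts gives
$$X_\delta=\pm\sum_p\big(\pi\sqrt3\,\delta^2\operatorname{curl}\psi(\delta p)+O(\delta^3)\big)\,\mathsf h(p),$$
where $p$ runs over $O(\delta^{-2})$ lattice points and the coefficients add up to zero. It is known that $\mathsf h(p)-\mathsf h(p')$ has variance $O(\log(2+|p-p'|))$, and that the covariances of macroscopic increments converge to those of $h_0$; see \cite{dt} and \cite[Lecture~12]{go}. Hence the variance tends to $V(\psi)$.
\end{proof}

\subsection{Final steps}

By Proposition~\ref{ap} below, the limits in Proposition~\ref{cp} are the cumulants of $2\pi\langle E,\psi\rangle$. This variable is a Gaussian plus an integral of $\log|\cF|$ against a test function. It has a finite exponential moment by Jensen's inequality, so it is determined by its moments. Hence $\langle E_\delta,\psi\rangle\to\langle E,\psi\rangle$ in law, and joint convergence follows by linearity.

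The holes are recovered from Gauss's law. For a real test function $\chi$, Poisson summation gives $\sum_b\chi(\delta b)-\sum_w\chi(\delta w)\to0$. Group this sum by tiles. A hole contributes $2\chi(\delta w)+O(\delta^2)$. A lozenge with $b-w=v$ contributes
$$\delta\,v\cdot\nabla\chi+\delta^2\Re(v^2\partial^2\chi)+\tfrac1{12}\delta^2\Delta\chi+O(\delta^3).$$
Since $v^2=-i\bar v/\sqrt3$, the second terms add up to $\delta$ times the pairing of $E_\delta$ with a fixed test function. The third terms form, apart from the holes, a Riemann sum for a multiple of $\int\Delta\chi=0$. Hence
$$2\langle\Pi_\delta,\chi\rangle+\langle E_\delta,\nabla\chi\rangle\to0$$
in probability. In the limit, $-\frac12\langle E,\nabla\chi\rangle=\frac1{2\pi}\int\log|\cF|\,\Delta\chi=\langle\Pi,\chi\rangle$. This proves Theorem~\ref{mt}.

For Corollary~\ref{tc}, let each black triangle point to the white triangle in its tile. Tilings of the large triangle are then the choices of pointers in which each white triangle receives an odd number. Let $D$ be the triangle of side $2n-3$ left after removing the three outer rows. The pointers starting in $D$ describe a free tiling of $D$. In the outer rows, the three corner pointers are forced and the other triangles form a cycle. Given the free tiling, one pointer on this cycle determines all the others by parity. The last parity condition holds automatically, since the total numbers of black and white triangles differ by $2n$. Each free tiling of $D$ thus has exactly two extensions, and we apply Theorem~\ref{mt} with $t=1$.

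\section*{Appendix. The Gaussian power series}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{theorem}{0}

Here we compute the cumulants of the limit field. Let $\zeta_1,\dots,\zeta_n\in\mathbb D$ have joint density proportional to $\prod_{j<k}|\zeta_j-\zeta_k|^2$, and put $\mathsf p_n(z)=\prod_j(z-\zeta_j)$. Let $\Xi(z)=\sum_{m\ge1}\xi'_mz^m/\sqrt m$, where the $\xi_m'$ are further independent standard complex Gaussians. In the first two lemmas, $\Omega=\mathbb D$. The first is a variation on an argument of Krishnapur \cite{kr}.

\begin{lemma}\label{ul}
Suitable multiples of $\mathsf p_n$ converge in law to $\cF e^\Xi$, locally uniformly on $\mathbb D$.
\end{lemma}

\begin{proof}
By \cite{zs}, the $\zeta_j$ are distributed as the eigenvalues of a Haar unitary matrix $\mathsf U$ of size $n+1$ with its first row and column removed. Thus $\mathsf p_n(z)=\det(z-\mathsf U)\big((z-\mathsf U)^{-1}\big)_{11}$, which is a multiple of
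$$\exp\Big(-\sum_{m\ge1}\frac{\Tr \mathsf U^{-m}}m\,z^m\Big)\sum_{m\ge1}\sqrt n\,(\mathsf U^{-m})_{11}\,z^{m-1}.$$
The variables $\Tr\mathsf U^{-m}/\sqrt m$ have second moment at most $1$ and converge to independent standard complex Gaussians \cite{ds}. Moreover,
$$(\mathsf U^{-m})_{11}=\frac{\sum_j\gamma_je^{-im\theta_j}}{\sum_j\gamma_j},$$
where $e^{i\theta_j}$ are the eigenvalues of $\mathsf U$ and the $\gamma_j$ are standard exponential variables, independent of each other and of the $\theta_j$. Since $n^{-1}\Tr\mathsf U^m\to0$ for $m\neq0$, the central limit theorem, applied conditionally on the $\theta_j$, shows that the $\sqrt n(\mathsf U^{-m})_{11}$ converge to independent standard complex Gaussians, independent of the traces. Their second moments are at most $2$. The tails of both series are therefore uniformly small on compact sets.
\end{proof}

The next lemma rests on a determinant formula for ratios of characteristic polynomials, of a type found by Berg\`ere \cite{be}. We derive the version that we need.

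\begin{lemma}\label{sl}
The $k$th cumulant of $2\Re\int\psi\,\mathsf p_n'/\mathsf p_n$ tends to $c_k$ as $n\to\infty$.
\end{lemma}

\begin{proof}
We use the measure $dA/\pi$ on $\mathbb D$, for which $e_m(z)=\sqrt m\,z^{m-1}$, $1\le m\le n$, are orthonormal. Subtracting from $1/(z-y)$ its projection on their span gives
$$\kappa_y(z)=\frac1{z-y}+\sum_{m=1}^nz^{m-1}\bar y^m.$$
For $y\ne y'$, direct integration yields
$$\langle\kappa_y,\kappa_{y'}\rangle=-\log|y-y'|^2+\log(1-y\bar y')-\sum_{m=1}^n\frac{(\bar yy')^m}m.$$
Put $k_n(x,x')=\sum_me_m(x)\overline{e_m(x')}$. Up to errors that tend to zero uniformly on compact sets, these three kernels are $\partial_zL(z,y)$, $-L(y,y')$ and $\partial_x\bar\partial_{x'}L(x,x')$.

For tuples $x$ and $y$ of equal length, let
$$W(x,y)=\det\Big(\frac{\mathsf p_n(x_j)}{\mathsf p_n(y_l)(x_j-y_l)}\Big).$$
The entries are the errors in Lagrange interpolation of $\kappa_{y_l}$ at $\zeta_1,\dots,\zeta_n$. Hence $\det(e_m(\zeta_j))\,W(x,y)$ is the determinant of the functions $e_m,\kappa_{y_l}$ evaluated at the points $\zeta,x$. We use Andr\'eief's identity in its bordered form \cite{kg},
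$$\frac1{n!}\int\det\big(\alpha_l(z)\big)_{z\in(\zeta,x)}\det\big(\beta_m(z)\big)_{z\in(\zeta,x')}
=\pm\det\begin{pmatrix}\int\alpha_l\beta_m&\alpha_l(x_j)\\ \beta_m(x'_j)&0\end{pmatrix},$$
where the integral on the left is over $\zeta$ and the sign depends only on the dimensions. Taking the Schur complement of the block $\langle e_l,e_m\rangle$ and transposing gives
\begin{equation}\label{rf}
\mathbb E\,W(x,y)\overline{W(x',y')}=\det\begin{pmatrix}\kappa_{y_l}(x_j)&k_n(x_j,x'_l)\\[1mm]
-\langle\kappa_{y_l},\kappa_{y'_j}\rangle&\overline{\kappa_{y'_j}(x'_l)}\end{pmatrix}.
\end{equation}
The sign is fixed by the leading pole as $x\to y$ and $x'\to y'$.

Now take the constant Laurent coefficient at each $x_j=y_j$ and $x'_j=y'_j$, and give the points $y_j$ the sign $+$ and the points $y'_j$ the sign $-$. The right side of \eqref{rf} becomes a determinant $\det\big(M_n^{\tau_j\tau_l}(z_j,z_l)\big)$. Here $M_n-M\to0$ uniformly on compact sets, with $L_0$ used on the diagonal. After conjugation by a diagonal matrix, $W$ becomes the determinant with diagonal entries $u(y_j)$, where $u=\mathsf p_n'/\mathsf p_n$, and off-diagonal entries $1/(y_j-y_l)$.

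Expand both sides in cycles. As in \cite{k2}, the sum of $\prod_j(y_j-y_{\sigma(j)})^{-1}$ over all cyclic permutations $\sigma$ of three or more points vanishes: as a function of one point, it has no poles and tends to zero at infinity. Comparing connected parts, we find that the joint cumulant of $u^{\tau_1}(z_1),\dots,u^{\tau_k}(z_k)$ at distinct points is
$$(-1)^{k-1}\sum_{\sigma\text{ cyclic}}\prod_jM_n^{\tau_j\tau_{\sigma(j)}}(z_j,z_{\sigma(j)}).$$
The only exception is $k=2$ with equal signs, where $(z_1-z_2)^{-2}$ or its conjugate is subtracted. Since $\int|\psi u|$ is bounded for fixed $n$, Fubini's theorem allows us to integrate against $\prod_j\psi^{\tau_j}(z_j)$. Dominated convergence then gives \eqref{ck}.
\end{proof}

\begin{proposition}\label{ap}
For any $\Omega$, the $k$th cumulant of $2\pi\langle E,\psi\rangle$ is $c_k$ for $k\ne2$, and $c_2+V(\psi)$ for $k=2$.
\end{proposition}

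\begin{proof}
Let first $\Omega=\mathbb D$. Comparing covariances, we may take $h=h_0-\pi^{-1}\Im\Xi$, with $h_0$, $\Xi$ and $\cF$ independent. Then
$$2\pi\langle E,\psi\rangle=2\Re\int\psi\,\frac{(\cF e^\Xi)'}{\cF e^\Xi}+2\pi\langle i\nabla h_0,\psi\rangle.$$
By Lemma~\ref{ul}, the first term is the limit in law of the variables in Lemma~\ref{sl}. All their moments are bounded, so its cumulants are the $c_k$. The second term is an independent Gaussian of variance $V(\psi)$.

For general $\Omega$, define $\tilde\psi$ on $\mathbb D$ by $\tilde\psi\circ\Phi=\psi/\overline{\Phi'}$. Passing from $(\mathbb D,\tilde\psi)$ to $(\Omega,\psi)$ adds the constant $\Re\int\psi\,\Phi''/\Phi'$ both to the random variable and to $c_1$. It leaves $c_k$ unchanged for $k\ge3$. Finally, it adds
$$2\Re\iint\psi(z)\psi(z')\,\partial_z\partial_{z'}\log\frac{\Phi(z)-\Phi(z')}{z-z'}$$
to $c_2$, and subtracts the same amount from $V$.
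\end{proof}

\end{document}
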